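\documentclass[11pt,letterpaper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{tikz-cd}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\RP}{\mathbf{R}P}
\newcommand{\CP}{\mathbf{C}P}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Kh}{\widehat{K}}
\newcommand{\hw}{\mathrm{hw}}
\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\Diff}{\mathrm{Diff}}
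\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\Int}{Int}

\title[Tubes, K-theory and nearby Lagrangians]{Tubes, K-theory and the nearby Lagrangian conjecture in odd dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the nearby Lagrangian conjecture fails for every closed spin$^c$ manifold of sufficiently large odd dimension. Moreover, the number of Hamiltonian isotopy classes of closed exact Lagrangians in the cotangent bundle tends to infinity with the dimension, uniformly in the manifold. Our Lagrangians are diffeomorphic to the base, and differ from the zero-section only over a ball. They are built with generating functions of tube type, defined over sphere bundles with exotic clutching functions. They are detected by classes in K-theory with $\Z/2^\infty$ coefficients on the cofibre of the Hatcher--Waldhausen map.
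\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Nearby Lagrangians over a general base}

A \emph{nearby Lagrangian} is a closed exact Lagrangian submanifold $L$ of the cotangent bundle of a closed connected manifold $M$. Arnold conjectured that the zero-section is the only one, up to Hamiltonian isotopy. This is true for several surfaces, including the sphere \cite{Hind}, the torus \cite{DGI} and the Klein bottle \cite{GWY}.

In all dimensions, nearby Lagrangians are topologically very close to the zero-section. The projection $L\to M$ is a homotopy equivalence \cite{Abouzaid,Kragh1,Guillermou}. It is simple \cite{AK}, and its normal invariant is $2$-torsion \cite{AACK,PS}. Abouzaid, Courte, Guillermou and Kragh \cite{ACGK} described every nearby Lagrangian by a twisted family of Waldhausen's tubes, and deduced that its stable Gauss map is zero on homotopy groups.

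Nevertheless, a recent preprint of OpenAI \cite{OpenAI} disproves the conjecture for $M=S^9\times S^{N-1}$, where $N$ is some large even integer. The construction depends on the shape of this base: the first factor parametrizes a family of tubes, and the second makes the resulting Lagrangian embedded. One may therefore ask whether the failure is confined to special manifolds. Our main result says that it is not.

\begin{thmintro}\label{thmA}
For every integer $r$ there is an integer $n(r)$ with the following property. If $M$ is a closed connected spin$^c$ manifold of odd dimension $n\geq n(r)$, then $T^*M$ contains $r$ nearby Lagrangians which are pairwise not Hamiltonian isotopic. Each of them is diffeomorphic to $M$, and agrees with the zero-section over the complement of a ball.
\end{thmintro}

There is no hypothesis on the fundamental group or on the Betti numbers. In large odd dimensions the theorem applies to spheres, tori, real projective spaces, compact Lie groups, cooriented contact manifolds, and all orientable manifolds with no $2$-torsion in $H^3(M;\Z)$.

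The modification of the zero-section does not depend on $M$. Call \emph{Lagrangian knot} a Lagrangian submanifold $L\subset T^*\R^n$ which is the image of an embedding of $\R^n$ equal to the zero-section outside a compact set. Let $g\colon M\to S^n$ be a smooth map. Choose a closed disc of regular values of $g$ and identify its interior with $\R^n$. We can pull $L$ back by $g$ over this disc, and extend the result by the zero-section. This gives a nearby Lagrangian $g^*L\subset T^*M$. It is diffeomorphic to $M$ because $g$ is a trivial bundle over the disc. We write $K_*$ for complex K-homology.

\begin{thmintro}\label{thmB}
For every sufficiently large odd $n$ there is a Lagrangian knot $L\subset T^*\R^n$ with the following property. Let $M$ be a closed connected manifold, and let $g\colon M\to S^n$ be a smooth map such that the image of
\[g_*\colon K_n(M)\to \widetilde K_n(S^n)=\Z\]
contains an odd integer. Then $g^*L$ is not Hamiltonian isotopic to the zero-section. Its lift to $J^1M$ is not even Legendrian isotopic to the zero-section.
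\end{thmintro}

If $M$ has such a map, so does its product with any closed connected manifold. Theorem~\ref{thmB} also disproves the conjecture for every closed spin$^c$ manifold $M$ of large even dimension with $b_1(M)>0$. Indeed, choose an embedded circle and a cooriented hypersurface with intersection number $1$. The Pontryagin--Thom map of the circle has degree $\pm1$ on the hypersurface, which is spin$^c$.

\subsection{Tubes and K-theory}

Let $\HH_N$ be the space of $h$-cobordisms on the disc $D^{N-1}$, and let $\HH=\colim_N\HH_N$. There is a map $\iota$ from $\HH$ to Waldhausen's tube space $\WW_\infty$, and a generating function of tube type over $M$ has a \emph{tube map} $M\to\WW_\infty$. Suppose that this tube map comes from a map $M\to\HH$. If the Lagrangian is isotopic to the zero-section, then $M\to\HH$ lifts along the Hatcher--Waldhausen map $\hw\colon G/O\to\HH$. This obstruction goes back to Kragh \cite{Kragh2} and is the one behind \cite{OpenAI}. We review it in Section~\ref{sec:tubes}.

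For a Lagrangian knot the obstruction is carried by the top cell of $M$. A non-zero homotopy class may well become trivial when it is pulled back by a degree one map $M\to S^n$. So it is not enough to find classes in the cokernel of $\hw$ on homotopy groups. We need invariants in a cohomology theory for which $M$ is orientable.

Let $Y$ be the infinite loop space which represents $K^{-1}(-;\Z/2^\infty)$, and let $P^k=S^{k-1}\cup_2e^k$ be the mod $2$ Moore space. For $k$ even we have $[P^k,Y]=\Z/2$.

\begin{thmintro}\label{thmC}
There are based maps $\kappa_i\colon\HH\to Y$, for $i\in\N$, such that every $\kappa_i\circ\hw$ is null-homotopic and the following holds. For every $r$ there is an integer $N$ such that, for all sufficiently large even $k$, the homomorphism
\[\kappa=(\kappa_i)_i\colon[P^k,\HH_N]\to\prod_{i\in\N}[P^k,Y]\]
takes at least $r$ values.
\end{thmintro}

The classes $\kappa_i$ come from the cyclotomic trace and from the line bundles of degree $2^i$ on $\CP^\infty$. Bökstedt's rational equivalence, which was used in \cite{ACGK} to prove a vanishing theorem, serves here to lift them to $\Z/2^\infty$ coefficients. Note that $N$ does not depend on $k$. This leaves enough room to realize the classes inside a ball.

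\begin{thmintro}\label{thmD}
For every $N\geq3$ there is a positive multiple $q$ of $8$ with the following property. Let $k$ be sufficiently large and set $n=k+q+1$. There is a map $z\colon S^n\to P^k$, surjective on reduced K-homology, such that every based map $\beta\colon P^k\to\HH_N$ determines a Lagrangian knot $L(\beta)\subset T^*\R^n$ satisfying:
\begin{enumerate}
\item $L(\beta)$ is tube generated by a generating function of tube type over $\R^n$ which is independent of the base point outside a compact set, and whose tube map $S^n\to\WW_\infty$ is homotopic to $\iota\circ\beta\circ z$;
\item up to compactly supported Hamiltonian isotopy, $L(\beta)$ depends only on the class of $\beta$ in the group $[P^k,\HH_N]$, the knot $L(0)$ is the zero-section, and $L(\beta+\beta')$ is obtained by placing $L(\beta)$ and $L(\beta')$ side by side.
\end{enumerate}
\end{thmintro}

Two ideas in the proof of Theorem~\ref{thmD} are taken from \cite{OpenAI}. One is to separate critical points by means of a sphere of linear functions. The other is to multiply the generating function by a large exponential, as in the usual passage from a Legendrian isotopy to a Lagrangian cobordism. Legendrians with prescribed families of tubes had been constructed earlier by Álvarez-Gavela, Igusa and Sullivan \cite{AIS}.

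Our contribution here is to place the sphere of linear functions inside $\R^n$ without losing the obstruction. We use an open subset of $\R^n$ which fibres over that sphere, with clutching functions given by the diffeomorphisms of Crowley, Schick and Steimle \cite{CSS}. Theorem~\ref{thmD} is proved in Section~\ref{sec:knots}, and the other three theorems in Section~\ref{sec:Ktheory}.

\begin{rem}
We do not obtain a value for $n(r)$. We also do not settle the conjecture for all manifolds of large dimension. Theorem~\ref{thmB} says nothing when $K_1(M)$ is finite, as for $S^{2m}$ and $\CP^m$, and its hypothesis can fail for odd-dimensional manifolds which are not spin$^c$.
\end{rem}

\section{Generating functions and the Hatcher--Waldhausen map}\label{sec:tubes}

\subsection{Tube spaces}\label{subsec:tubespaces}

A \emph{tube} of index $i$ is a hypersurface of $\R\times\R^l$ which is a horizontal hyperplane at infinity, and is isotopic to the boundary of the lower half-space with one trivial $i$-handle attached. There are two stabilizations, which thicken the region below, respectively above, the hypersurface. The space $\WW_\infty$ is the colimit of the spaces of tubes under both. A linear subspace $V\subset\R^l$ determines a \emph{rigid tube}, whose handle has as core the unit hemisphere in $\R\times V$. This defines a map $BO\to\WW_\infty$.

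We view an $h$-cobordism on $D^{N-1}$ as a hypersurface in $D^{N-1}\times[-1,1]$ which is standard near the boundary. It can then be grafted onto a fixed tube along a small disc. This commutes with stabilization and defines the map $\iota\colon\HH\to\WW_\infty$. The position of the disc does not matter, since tubes become connected after stabilization.

\begin{thm}\label{thm:background}
\begin{enumerate}
\item \emph{(Waldhausen \cite{Waldhausen})} There is a map of homotopy fibration sequences
\begin{equation}\label{eq:square}
\begin{tikzcd}
G/O\ar[r]\ar[d,"\hw"']&BO\ar[r]\ar[d]&BG\ar[d,equal]\\
\HH\ar[r,"\iota"]&\WW_\infty\ar[r]&BG.
\end{tikzcd}
\end{equation}
In particular the left square is homotopy cartesian.
\item \emph{(Bökstedt \cite{Bokstedt})} The map $BO\to\WW_\infty$, and hence $\hw$, is a rational equivalence.
\item \emph{(Rognes \cite{Rognes1})} The space $\HH$ has an infinite loop structure for which $\hw$ is an infinite loop map, where $G/O$ has the Whitney sum structure.
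\item \emph{(Waldhausen--Jahren--Rognes \cite{WJR})} As a space, $\HH$ is equivalent to $\Omega^\infty\Sigma^{-1}\Wh$, where $\Wh$ is the smooth Whitehead spectrum of a point.
\end{enumerate}
\end{thm}

We shall not identify the infinite loop structures in (3) and (4).

Let $\DD_N$ be the space of smooth compact submanifolds of $\R^N$ diffeomorphic to $D^N$, based at the unit ball. A disc placed above a horizontal hyperplane gives a tube of index $0$, so we have a map $j\colon\DD_N\to\WW_\infty$. Grafting onto the boundary of the unit ball gives a based map $\HH_N\to\DD_N$. By the description of $\iota$ above, the composition
\begin{equation}\label{eq:discs}
\HH_N\to\DD_N\xrightarrow{\ j\ }\WW_\infty
\end{equation}
is homotopic to the restriction of $\iota$.

\subsection{The obstruction}

We use the terminology of \cite[Section 3]{ACGK}. A generating function $f\colon M\times\R\times\R^l\to\R$ is \emph{linear at infinity} if
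\[f(x,w,\xi)=w+a(x,\xi)+\epsilon(x,w,\xi),\]
where the support of $\epsilon$ is proper over $M$. The shear $w\mapsto w+a(x,\xi)$ makes the level sets of $f_x$ horizontal at infinity. The function $f$ is \emph{of tube type} if, for every $x$, zero is a regular value of $f_x$ and $\{f_x=0\}$ is a tube. In this case $f$ generates a Legendrian $\Lambda_-\sqcup\Lambda_+$, where $\Lambda_-$ corresponds to the negative critical values and $\Lambda_+$ to the positive ones. One says that $f$ \emph{tube generates} $\Lambda_-$, and also its projection to $T^*M$.

The level sets $\{f_x=0\}$ define the \emph{tube map} $t(f)\colon M\to\WW_\infty$. Its homotopy class is unchanged by deformations through functions of tube type. It is also unchanged by stabilization with a constant non-degenerate quadratic form, cut off so as to preserve linearity at infinity \cite[Section 4.1]{ACGK}.

\begin{prop}\label{prop:obstruction}
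Let $M$ be closed, and let $f$ be a generating function of tube type over $M$ with $t(f)\simeq\iota\circ\gamma$ for some map $\gamma\colon M\to\HH$. If $\Lambda_-$ is embedded and Legendrian isotopic to the zero-section, then $\gamma$ lifts up to homotopy along $\hw$.
\end{prop}

\begin{proof}
Since the left square of \eqref{eq:square} is homotopy cartesian, it suffices to lift $t(f)$ to $BO$.

Translate $\Lambda_-$ far down in $J^1M=T^*M\times\R$, and then apply the translate of the given isotopy. This joins $\Lambda_-$ to the $1$-jet of a negative constant, within $T^*M\times(-\infty,0)$. Extend it to a contact isotopy with compact support in that region. By the homotopy lifting property (\cite{Chekanov,EG}; see \cite[Section 3.1]{ACGK} for functions linear at infinity), a stabilization of $f$ deforms through generating functions linear at infinity for the moving Legendrians. Zero is never a fibrewise critical value, so the tube map changes by a homotopy. We may therefore assume that each $f_x$ has exactly one critical point in $\{f_x\leq0\}$, and that it is non-degenerate.

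After the shear, $f=w$ outside a compact set. Choose $c>0$ such that $f=w$ near $\{w\leq-c\}$, and choose a fibrewise gradient equal to $\partial_w$ outside a compact subset of $\{w>-c\}$. Let $V\to M$ be the negative eigenbundle of the Hessian at the critical points in $\{f\leq 0\}$. The descending manifolds give a family of embeddings of discs
\[(D(V_x),S(V_x))\to(\{w\geq-c\},\{w=-c\}).\]
By Morse theory with parameters, the family of sublevel sets $\{f_x\leq0\}$ is isotopic to the family of unions of $\{w\leq-c\}$ with thin tubular neighbourhoods of these discs.

Adding positive squares to $f$ raises the codimension of the discs and does not change $V$. Once the codimension is large compared with $\dim M$ and the rank of $V$, general position shows that the family of embeddings is isotopic to a family of unit hemispheres. Thus $t(f)$ is homotopic to the family of rigid tubes defined by $V$.
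\end{proof}

\section{Families of discs and Lagrangian knots}\label{sec:knots}

Throughout this section $N\geq3$ is fixed. We write $X^+$ for the one-point compactification of $X$.

\subsection{Open sets fibred over a sphere}

\begin{dfn}
A \emph{fibred open set} consists of open subsets $E\subset\R^n$ and $B\subset\R^m$, with $m\geq1$, together with a proper submersion
\[E\to B\times S^{N-1}.\]
Its \emph{collapse map} is the composition $c\colon S^n=(\R^n)^+\to E^+\to B^+$.
\end{dfn}

We need a fibred open set whose collapse map is non-zero in K-homology. A family of compactly supported diffeomorphisms of $\R^d$, parametrized by $\R^i$ and trivial outside a compact set, assembles to a compactly supported diffeomorphism of $\R^{d+i}$. Hence an element of $\pi_i\Diff_c(\R^d)$ determines a homotopy sphere of dimension $d+i+1$. Recall that the $\alpha$-invariant of a closed spin manifold of dimension $8j+1$ is its Dirac index in $KO_{8j+1}=\Z/2$.

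\begin{thm}[Crowley--Schick--Steimle \cite{CSS}]\label{thm:CSS}
For every $j\geq1$ there is an element of order $2$ in $\pi_{8j-6}\Diff_c(\R^6)$ whose homotopy sphere $\Sigma^{8j+1}$ has non-zero $\alpha$-invariant.
\end{thm}

Fix $j$ such that $q=8j$ satisfies $q\geq N+5$, and set $d=q+1-N\geq6$. Assembling $d-6$ of the parameters gives an element of order $2$ in $\pi_{N-1}\Diff_c(\R^d)$ with the same homotopy sphere $\Sigma$. It extends to a based map
\[\psi\colon P^N\to\Diff_c(\R^d)\subset\Diff(S^d).\]
Use $\psi$ as the clutching function of an $S^d$-bundle over the suspension $P^{N+1}=\RP^2\wedge S^{N-1}$. Let
\[\EE\to\RP^2\times S^{N-1}\]
be its pull-back, taken to be a smooth bundle. The fibres of $\EE\to\RP^2$ are diffeomorphic to $S^{N-1}\times S^d$ and have dimension $q$.

\begin{lem}\label{lem:framing}
The vertical tangent bundle of $\EE\to\RP^2$ is stably trivial.
\end{lem}

\begin{proof}
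Tangent bundles of spheres are stably trivial. So the bundle in question is stably pulled back from the bundle $\eta$ over $P^{N+1}\wedge S^d=P^{8j+2}$ whose clutching function is the derivative
\[d\psi\colon P^N\wedge S^d\to GL_d(\R).\]
For a compactly supported diffeomorphism $\phi$ of $\R^d$, consider the self-maps
\[e\mapsto\frac{\phi(x+te)-\phi(x)}{|\phi(x+te)-\phi(x)|},\qquad x\in\R^d,\quad 0<t<\infty,\]
of $S^{d-1}$. They converge to the normalized derivative as $t\to0$, and to the identity as $t\to\infty$. They also converge to the identity as $x\to\infty$, uniformly in $t$. Hence the spherical fibration of $\eta$ is trivial.

Adams \cite[Theorems 1.1 and 1.3]{Adams} proved that the $J$-homomorphism is injective on $\pi_{8j}O$, and maps $\pi_{8j+1}O=\Z/2$ isomorphically onto a direct summand of $\pi^s_{8j+1}$. By the first fact, $\eta$ is stably trivial on $S^{8j+1}\subset P^{8j+2}$. It is therefore stably pulled back from the top cell, where it is given by an element of $\pi_{8j+1}O$. The spherical fibration is trivial over $P^{8j+2}$, so the image of this element under $J$ is divisible by $2$. By the second fact, the element is zero.
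\end{proof}

Choose a stable trivialization. The Pontryagin--Thom construction then associates to the bundle $\EE\to\RP^2$ a stable cohomotopy class $\theta\in\pi^{-q}(\RP^2)$.

\begin{lem}\label{lem:index}
The image of $\theta$ in $K^{-q}(\RP^2)=\Z\oplus\Z/2$ is the element of order~$2$.
\end{lem}

\begin{proof}
Let $\theta_\R$ be the image of $\theta$ in $KO^{-q}(\RP^2)$. Its restriction to a point is the Dirac index of $S^{N-1}\times S^d$, which is zero. Its restriction to the circle $\RP^1$ lies in $\widetilde{KO}{}^{-q}(S^1)=KO_{q+1}$, and is the $\alpha$-invariant of the part of $\EE$ over this circle. By construction this part is
\[(S^1\times S^{N-1}\times S^d)\,\#\,\Sigma.\]
The first summand bounds for each of its spin structures, so the $\alpha$-invariant is $\alpha(\Sigma)\neq0$.

As $q$ is a multiple of $8$, the group $\widetilde{KO}{}^{-q}(\RP^2)$ is cyclic of order $4$, generated by the reduced class of the tautological line bundle. Its even elements restrict to zero on $\RP^1$, so $\theta_\R$ is a generator. The complexification of the tautological line bundle has non-zero first Chern class, and the lemma follows.
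\end{proof}

\begin{prop}\label{prop:model}
Let $k$ be sufficiently large, $m=k+1$ and $n=m+q$. There is a fibred open set $E\subset\R^n$, $B\subset\R^m$, and a based map $\varpi\colon B^+\to P^k$, such that
\[z=\varpi\circ c\colon S^n\to P^k\]
is surjective on reduced K-homology. One may take $E=E'\times\R$ and $B=B'\times\R$, where the submersion is a product with the identity of $\R$ and $\varpi$ is a suspension.
\end{prop}

\begin{proof}
Embed $\RP^2$ in $\R^m$, with normal bundle $\nu$, and let $B$ be an open tubular neighbourhood. Embed $\EE$ in $\R^{m+q}$, and let $E$ be an open tubular neighbourhood. For $m$ large, the chosen stable trivialization identifies the normal bundle of $\EE$ with the pull-back of $\nu$. This identifies $E$ with the pull-back of $\EE$ to $B\times S^{N-1}$, so we have a fibred open set.

The space $B^+$ is the Thom space of $\nu$. Under Atiyah duality, the stable class of $c\colon S^n\to B^+$ corresponds to $\theta\in\pi^{-q}(\RP^2)$. Hence the image of the generator of $\widetilde K_n(S^n)$ in $\widetilde K_n(B^+)\simeq K^{-q}(\RP^2)$ is the element of order $2$, by Lemma~\ref{lem:index}.

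The stable splitting of $\RP^2_+$ as $\RP^2\vee S^0$ dualizes to a splitting $B^+\simeq P^{m-1}\vee S^m$, which exists on the level of spaces since $m$ is large. Let $\varpi$ be the projection to $P^{m-1}=P^k$. It maps the element of order $2$ to the generator of $\widetilde K_n(P^k)=\Z/2$, and $\widetilde K_{n+1}(P^k)=0$.

For the last assertion, apply this construction with $k-1$ in place of $k$ and take the product with $\R$.
\end{proof}

\subsection{The generating function of a family of discs}

\begin{prop}\label{prop:knot}
Let $(E,B)$ be a fibred open set with $n\geq5$. Let $(\Delta_b)_{b\in B}$ be a smooth family in $\DD_N$ which is equal to the unit ball outside a compact subset of $B$. Then there is a generating function $f$ of tube type over $\R^n$ such that:
\begin{itemize}
\item $f_x$ is independent of $x$ outside a compact subset of $E$;
\item $f$ tube generates a Lagrangian knot $L(\Delta)$;
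\item the tube map $S^n\to\WW_\infty$ of $f$ is homotopic to $j\circ\Delta\circ c$.
\end{itemize}
\end{prop}

\begin{proof}
\emph{Step 1: a function over $B\times S^{N-1}$.}
Let $d_b$ be the signed distance to $\partial\Delta_b$, negative inside $\Delta_b$, and let $\nu_b$ be the outward unit normal. Choose a compact set $C\subset B$, a small $\epsilon>0$ and a smooth family of functions $\rho_b\colon\R^N\to\R$ such that:
\begin{itemize}
\item $\Delta_b=\{\rho_b\leq0\}$;
\item $\{|\rho_b|\leq\epsilon\}$ is a tubular neighbourhood of $\partial\Delta_b$, on which $\rho_b=(1+d_b)^2-1$;
\item $\rho_b(y)=|y|^2-1$ if $b\notin C$, and also if $|y|$ is large.
\end{itemize}
On $\{|\rho_b|\leq\epsilon\}$ we have $|\nabla\rho_b|=2\sqrt{1+\rho_b}$. For $(y,u)\in\R^N\times\R$ put
\[\hat\rho_b(y,u)=\rho_b(y)+u^2.\]
Choose $R$ such that $|(y,u)|\leq R$ on $\{\hat\rho_b\leq\epsilon\}$, and $\delta>0$ such that $|\nabla\hat\rho_b|\geq\delta$ on $\{|\hat\rho_b|\leq\epsilon\}$, for all $b$.

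Next choose a smooth non-decreasing function $\varphi\colon\R\to\R$, constant on $(-\infty,-\epsilon]$ and on $[\epsilon,\infty)$, such that:
\begin{itemize}
\item the equation $2\sqrt{1+s}\,\varphi'(s)=1$ has exactly two solutions in $[-\epsilon,\epsilon]$, namely $0$ and some $s_1>0$, and both are simple;
\item $\varphi(0)=-2R$ and $\varphi(s_1)=2R$;
\item $\varphi'>1/\delta$ wherever $|\varphi|\leq R$.
\end{itemize}
For $(b,v)\in B\times S^{N-1}$ define
\begin{equation}\label{eq:G}
G(b,v;y,u)=\langle v,y\rangle+\varphi(\hat\rho_b(y,u)).
\end{equation}

At a fibrewise critical point, $\varphi'\,\nabla\rho_b=-v$ and $u\varphi'=0$. So the fibrewise critical set is given by
\[u=0,\qquad\rho_b(y)\in\{0,s_1\},\qquad v=-\nabla d_b(y).\]
It is cut out transversely. Indeed, varying $v$ moves the fibrewise gradient in all directions of $v^\perp\subset\R^N$. Varying $y$ along $\nabla d_b$ moves it in the direction of $v$, because the two solutions are simple. Varying $u$ moves it in the last direction, because $\varphi'\neq0$.

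The critical values are $\langle v,y\rangle-2R<0$ where $\rho_b=0$, and $\langle v,y\rangle+2R>0$ where $\rho_b=s_1$. Thus zero is a regular value, and the negative part of the critical set is identified with
\[S=\{(b,y):y\in\partial\Delta_b\},\qquad v=-\nu_b(y).\]

\emph{Step 2: the tube map.}
Let $A_v\in SO(N+1)$ be the quarter turn in the plane spanned by $v$ and $\partial_u$ which takes $v$ to $\partial_u$. Call $w$ the last coordinate of $\R^{N+1}$. The function $G(b,v;A_v^{-1}\,\cdot\,)$ equals $w+\varphi(\epsilon)$ outside the ball of radius $R$. For $b\notin C$ it is independent of $(b,v)$, because $\hat\rho_b$ is then invariant under rotations. We pull it back to $E$ and extend it over $\R^n$ by this fixed function, whose two critical points are non-degenerate. The result is a generating function $f^0$ over $\R^n$ which is linear at infinity.

The set $\{G\leq0\}$ is the disjoint union of the half-space $\{\langle v,y\rangle\leq-\varphi(\epsilon)\}$ and a compact part contained in $\{\hat\rho_b<\epsilon\}$. On $\{\hat\rho_b\leq\epsilon\}$ consider the functions
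\[G_s=s\langle v,y\rangle+\varphi\circ\hat\rho_b,\qquad s\in[0,1].\]
They are positive on the boundary. At a zero of $G_s$ we have $|\varphi|\leq R$, so $|\nabla G_s|\geq\delta\varphi'-1>0$. The compact part of $\{G\leq0\}$ is therefore isotopic to a sublevel set of $\hat\rho_b$, and then to $\{\hat\rho_b\leq0\}$. This last set is a rounding of $\Delta_b\times[-1,1]$, that is, the stabilization of $\Delta_b$.

Hence $f^0$ is of tube type, and over a point of $E$ its tube is isotopic to the tube of index $0$ defined by the disc $A_v\{\hat\rho_b\leq0\}$. Finally we shrink the angle of $A_v$ to zero. For $b\notin C$ the tubes remain independent of $(b,v)$ during all these isotopies, so the isotopies extend over $S^n$. We conclude that $t(f^0)\simeq j\circ\Delta\circ c$.

\emph{Step 3: embeddedness.}
Let $b_1$ be the first coordinate on $B$, and let $T>0$. Choose a smooth function $\lambda\colon B\to(0,\infty)$ which equals $e^{Tb_1}$ near $C$ and $1$ outside a compact set. We claim that, for $T$ large, the Lagrangian immersion $S\to T^*(B\times S^{N-1})$ generated by $\lambda G$ is injective.

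If $b\notin C$, then $v=-\nu_b(y)$ already determines $y$. Let $b\in C$, and write $y^\perp=y-\langle v,y\rangle v$. At the point $(b,y)\in S$ we have
\[\partial_v(\lambda G)=\lambda\,y^\perp,\qquad
\partial_{b_1}(\lambda G)=\lambda T\bigl(\langle v,y\rangle-2R+T^{-1}\partial_{b_1}G\bigr).\]
So it suffices to show that the map
\[y\mapsto\bigl(v,\ y^\perp,\ \langle v,y\rangle+T^{-1}\partial_{b_1}G\bigr)\]
is injective on $\partial\Delta_b$. For $T=\infty$ it is an embedding, since $y=y^\perp+\langle v,y\rangle v$. Embeddings of a closed manifold form a $C^1$-open set and $C$ is compact, so the claim follows.

Fix such a $T$. Pull $\lambda$ back to $E$ and extend it by $1$. Let $f$ be the function $\lambda f^0$, with the coordinate $w$ rescaled by $1/\lambda$ so that it is again linear at infinity. It is of tube type, and $t(f)\simeq t(f^0)$. The pull-back of an embedded Lagrangian by a submersion is embedded. Hence $f$ tube generates an embedded exact Lagrangian $L(\Delta)\subset T^*\R^n$, which is the zero-section outside a compact set.

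\emph{Step 4: the diffeomorphism type.}
The part of $L(\Delta)$ over $E$ is the fibre product of $S$ and $E$ over $B\times S^{N-1}$. Consider
\[X=\{(b,y):|y|\leq R,\ y\notin\Int\Delta_b\}.\]
This is a bundle of annuli over $B$. Its inner boundary is $S$, and its outer boundary is a copy of $B\times S^{N-1}$.

We claim that there is a smooth map $\chi\colon X\to S^{N-1}$ which equals $\nu_b(y)$ on $S$, and equals $y/|y|$ on the outer boundary and for $b$ outside a compact set. Choose a section $o_b\in\Int\Delta_b$ which vanishes outside a compact set, and start with $(y-o_b)/|y-o_b|$. On the outer boundary this map is homotopic to $y/|y|$. On $S$ we can move the point $o_b$ inside $\Int\Delta_b$ to $y-s\nu_b(y)$, for a small $s>0$. This can be done continuously in $(b,y)$ because the discs are contractible, and radially when $b$ is outside a compact set. It gives a homotopy to $\nu_b(y)$. Inserting the two homotopies in collars proves the claim.

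Pull $E$ back to $X$ by the map $(b,-\chi)$. We obtain a cobordism from the part of $L(\Delta)$ over $E$ to $E$ itself. It is a fibre bundle over $X$, so it deformation retracts onto each of its ends. Outside a compact set it is the product $E\times[1,R]$, and we extend it by the product over the rest of $\R^n$. The result is an $h$-cobordism between $L(\Delta)$ and $\R^n$, trivialized outside a compact set. By the $h$-cobordism theorem, $L(\Delta)$ is a Lagrangian knot.
\end{proof}

\subsection{Proof of Theorem~\ref{thmD}}

Take $q$ as above, and $(E,B)$, $\varpi$ and $z$ as in Proposition~\ref{prop:model}. Given $\beta\colon P^k\to\HH_N$, represent the based homotopy class of
\[B^+\xrightarrow{\ \varpi\ }P^k\xrightarrow{\ \beta\ }\HH_N\to\DD_N\]
by a smooth family $\Delta$ which is the unit ball outside a compact set. Put $L(\beta)=L(\Delta)$. Property (1) follows from Proposition~\ref{prop:knot} and \eqref{eq:discs}.

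For (2), note that the construction can be carried out for a one-parameter family of data, since $T$ may be increased at will. Any two sets of auxiliary choices can be joined in this way. So homotopic families $\Delta$ give knots which are joined by an exact Lagrangian isotopy fixed outside a compact set, and hence by a compactly supported Hamiltonian isotopy. The constant family, with $\lambda=1$, gives the zero-section.

Finally, $\varpi$ is a suspension in the last coordinate of $B=B'\times\R$. So $\beta+\beta'$ is represented by a family which is the union of a family for $\beta$, supported in $B'\times(-\infty,0)$, and a family for $\beta'$, supported in $B'\times(0,\infty)$. We can take $\lambda=1$ near $B'\times\{0\}$. As $E=E'\times\R$, the resulting knot is $L(\beta)$ over the half-space $\{x_n<0\}$ and $L(\beta')$ over $\{x_n>0\}$.
\qed

\section{K-theory classes on the space of $h$-cobordisms}\label{sec:Ktheory}

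\subsection{Periodic homotopy groups}

Let $L_{K(1)}$ denote localization of spectra with respect to mod $2$ complex K-theory, and let $\Kh=L_{K(1)}KU$ be $2$-adic K-theory. For a spectrum $X$ put
\[V_k(X)=[\Sigma^\infty P^k,L_{K(1)}X].\]
For $k$ large, the Adams map $P^{k+8}\to P^k$ exists as a map of spaces and induces an isomorphism in K-theory \cite{Adams}. We use the following standard facts.
\begin{enumerate}
\item[(a)] $V_k(X)=\colim_t[\Sigma^\infty P^{k+8t},X]$, the colimit being taken along Adams maps \cite{Bousfield1}. These groups are finite for $X=ko$, for $X=ku$, and for finite spectra.
\item[(b)] $L_{K(1)}X$ depends only on the space $\Omega^\infty X$, and indeed only on any of its connective covers \cite{Bousfield2}.
\item[(c)] There is a natural convergent spectral sequence
\[H^s(\Z_2^\times;K_t(X;\Z/2))\Longrightarrow V_{t-s}(X),\]
where $\Z_2^\times$ acts by Adams operations and cohomology is continuous. This is the K-based Adams spectral sequence, see \cite[Chapter 8]{Ravenel2}.
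\item[(d)] The ring $\Lambda=[\Kh,\Kh]$ is the completed group ring $\Z_2[[\Z_2^\times]]$, which is Noetherian. The $\Lambda$-module $[KO,\Kh]=\Z_2[[\Z_2^\times/\pm1]]$ is cyclic. Both descriptions are dual to the computation of cooperations in \cite{AHS}.
\end{enumerate}

The next lemma is a version of Ravenel's computation of the K-local homotopy groups of $\CP^\infty$ \cite{Ravenel1}. Let $H$ be the Hopf line bundle. For $i\geq0$, let
\[\ell_i\colon\Sigma^\infty\CP^\infty\to KU\]
classify $H^{2^i}-1$, where $\Sigma^\infty$ denotes the reduced suspension spectrum.

\begin{lem}\label{lem:CP}
For $k$ even, the maps $\ell_i$ induce an isomorphism
\[V_k(\Sigma^\infty\CP^\infty)\simeq\bigoplus_{i\geq0}V_k(KU)=\bigoplus_{i\geq0}\Z/2.\]
\end{lem}

\begin{proof}
Pairing with the powers of $H$ identifies $K_0(\CP^\infty)$ with the ring of integer-valued polynomials on $\Z$. By Mahler's theorem, $\widetilde K_0(\CP^\infty;\Z/2)$ is therefore the group of locally constant functions $\Z_2\to\Z/2$ which vanish at $0$. The Adams operations act by rescaling the variable, and the odd groups are zero. Similarly $K_0(KU;\Z/2)$ is the group $C(\Z_2^\times)$ of locally constant functions $\Z_2^\times\to\Z/2$, and $\ell_0$ induces restriction to the units \cite{AHS}. Since $\ell_i$ is the composition of $\ell_0$ with the $2^i$-th power map of $\CP^\infty$, it sends a function $F$ to $x\mapsto F(2^ix)$.

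The set $\Z_2\setminus\{0\}$ is the disjoint union of the sets $2^i\Z_2^\times$. So the $\ell_i$ identify $\widetilde K_0(\CP^\infty;\Z/2)$ with $\bigoplus_iC(\Z_2^\times)$. The module $C(\Z_2^\times)$ is coinduced. It has no higher cohomology, and its invariants are the constants. The lemma now follows from (c).
\end{proof}

By Theorem~\ref{thm:background}(3), there is a connective spectrum $\hh$ with $\Omega^\infty\hh=\HH$, and a map of spectra $\hw\colon g/o\to\hh$ which deloops the Hatcher--Waldhausen map.

\begin{lem}\label{lem:infinite}
There are maps $\mu_i\colon\hh\to\Kh$, for $i\geq0$, such that for every even $k$ the induced homomorphism $V_k(\hh)\to\prod_iV_k(\Kh)$ has infinite image.
\end{lem}

\begin{proof}
By Theorem~\ref{thm:background}(4) and fact (b), we have $L_{K(1)}\hh\simeq L_{K(1)}\Sigma^{-1}\Wh$. Rognes \cite{Rognes2} proved that, after $2$-completion, there are cofibre sequences
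\[\Sigma^{-1}\Wh\to\CP^\infty_{-1}\to F\qquad\text{and}\qquad F\to\Sigma^{-2}ku\to\Sigma^3ko.\]
Here $F$ is the fibre of the cyclotomic trace, and $\CP^\infty_{-1}$ is the Thom spectrum of $-H$. Collapsing the two bottom cells of $\CP^\infty_{-1}$ gives $\Sigma^\infty\CP^\infty$. We obtain a map
\[L_{K(1)}\hh\to L_{K(1)}\Sigma^\infty\CP^\infty.\]
By (a), the groups $V_*$ of $F$ and of the two-cell complex are finite. Hence this map has finite cokernel on each $V_k$. Let $\mu_i$ be its composition with $L_{K(1)}\ell_i$, restricted to $\hh$. The result follows from Lemma~\ref{lem:CP}.
\end{proof}

\subsection{Proof of Theorem~\ref{thmC}}

We first correct the maps $\mu_i$ so that they vanish on $g/o$. There is a cofibre sequence $sg\to g/o\to bso$. By (b), the $K(1)$-localizations of $sg$ and $bso$ are those of the sphere spectrum and of $KO$. It follows from (d) that $[g/o,\Kh]$ is a finitely generated module over the Noetherian ring $\Lambda$. So the submodule generated by all the classes $\mu_i\circ\hw$ is generated by those with $i<e$, for some $e$. We can thus find elements $a_{il}\in\Lambda$ such that each map
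\[\mu_i'=\mu_{e+i}-\sum_{l<e}a_{il}\circ\mu_l\colon\hh\to\Kh,\qquad i\in\N,\]
is null on $g/o$.

Let $k$ be even. The elements of $V_k(\hh)$ killed by $\mu_0,\dots,\mu_{e-1}$ form a subgroup of finite index, and on this subgroup $\mu'_i$ agrees with $\mu_{e+i}$. By Lemma~\ref{lem:infinite}, the homomorphism
\begin{equation}\label{eq:infinite}
(\mu'_i)_i\colon V_k(\hh)\to\prod_iV_k(\Kh)
\end{equation}
still has infinite image.

Let $\mm$ be the cofibre of $\hw\colon g/o\to\hh$. Each $\mu'_i$ extends to a map $\mm\to\Kh$. By Theorem~\ref{thm:background}(2), the spectrum $\mm$ is rationally trivial. In view of the fibre sequence
\[\Sigma^{-1}KU/2^\infty\to\Kh\to\Kh\otimes\Q,\]
the extension lifts to a map $\mm\to\Sigma^{-1}KU/2^\infty$. We define $\kappa_i$ to be the composition
\[\HH\to\Omega^\infty\mm\to\Omega^\infty\Sigma^{-1}KU/2^\infty=Y.\]
It factors through $\Omega^\infty\mm$, so $\kappa_i\circ\hw$ is null-homotopic.

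Now fix $r$. Consider each of the four even residues modulo $8$. By \eqref{eq:infinite} and (a), there is a large integer $k_0$ in this residue class, and there are $r$ based maps $P^{k_0}\to\HH$, on which $(\mu'_i)_i$ takes distinct values. The same is then true of $\kappa$. Altogether we have chosen $4r$ maps from finite complexes to $\HH$, so they all factor up to homotopy through $\HH_N$ for some $N\geq3$.

Precomposing with iterated Adams maps gives $r$ maps $P^k\to\HH_N$ for every sufficiently large even $k$. The Adams maps induce bijections on $[-,Y]$, so $\kappa$ takes distinct values on these $r$ maps.
\qed

\subsection{Proof of Theorems~\ref{thmA} and~\ref{thmB}}

Fix $r\geq2$. Let $N\geq3$ be given by Theorem~\ref{thmC}, and let $q$ be given by Theorem~\ref{thmD}. If $n$ is odd then $k=n-q-1$ is even, and for $n$ large enough both theorems apply to $k$. We fix such an $n$.

\begin{prop}\label{prop:detect}
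Let $g\colon M\to S^n$ be as in Theorem~\ref{thmB}, and let $\beta\in[P^k,\HH_N]$. If the lift of $g^*L(\beta)$ to $J^1M$ is Legendrian isotopic to the zero-section, then $\kappa(\beta)=0$.
\end{prop}

\begin{proof}
The generating function of $L(\beta)$ is independent of the base point outside a compact subset of the disc of regular values. Extend it over $S^n$ and pull it back by $g$. We get a generating function of tube type over $M$ which tube generates $g^*L(\beta)$. Its tube map is homotopic to $\iota\circ\beta\circ z\circ g$. By Proposition~\ref{prop:obstruction}, the map $\beta\circ z\circ g\colon M\to\HH$ lifts along $\hw$. Therefore, for every $i$,
\[g^*z^*[\kappa_i\circ\beta]=0\quad\text{in }K^{-1}(M;\Z/2^\infty).\]

The group $\Z/2^\infty$ is injective. So for a finite complex $X$ the universal coefficient theorem gives a natural isomorphism
\[K^{-1}(X;\Z/2^\infty)\simeq\operatorname{Hom}(K_{-1}(X),\Z/2^\infty).\]
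Since $n$ is odd, $K_{-1}\simeq K_n$. By the hypothesis on $g$ and by Theorem~\ref{thmD}, the composition
\[K_n(M)\xrightarrow{\ g_*\ }\widetilde K_n(S^n)=\Z\xrightarrow{\ z_*\ }\widetilde K_n(P^k)=\Z/2\]
is surjective. Hence $g^*z^*$ is injective on $[P^k,Y]$, and $\kappa_i\circ\beta$ is null-homotopic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Take $r=2$, choose $\beta$ with $\kappa(\beta)\neq0$, and put $L=L(\beta)$. A Hamiltonian isotopy of exact Lagrangians lifts to a Legendrian isotopy, so both assertions follow from Proposition~\ref{prop:detect}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Let $M$ be a closed connected spin$^c$ manifold of dimension $n$. Given an oriented nearby Lagrangian $L_0\subset T^*M$ and a Lagrangian knot $L$, we define $L_0\#L$ as follows. Choose an orientation-preserving embedding of an $n$-disc in $L_0$ and a Weinstein neighbourhood of $L_0$. Replace the interior of the disc by a copy of $L$, shrunk in the fibre direction so that it fits in the neighbourhood. Any two sets of choices are joined by a path, which gives an exact Lagrangian isotopy. Hence the Hamiltonian isotopy class of $L_0\#L$ depends only on the classes of $L$ and of the oriented Lagrangian $L_0$.

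For $\beta\in[P^k,\HH_N]$ put $L_M(\beta)=M\#L(\beta)$, where $M$ stands for the zero-section. This Lagrangian is diffeomorphic to $M$ and agrees with the zero-section over the complement of a ball. We orient it so that its projection to $M$ has degree $1$. Hamiltonian isotopies preserve this convention.

Suppose that $L_M(\beta)$ and $L_M(\beta')$ are Hamiltonian isotopic. By Theorem~\ref{thmD}(2) there are Hamiltonian isotopies
\[L_M(\beta-\beta')\simeq L_M(\beta)\#L(-\beta')\simeq L_M(\beta')\#L(-\beta')\simeq L_M(0)\simeq M.\]
On the other hand, $L_M(\beta-\beta')=g^*L(\beta-\beta')$, where $g\colon M\to S^n$ collapses the complement of a ball. The spin$^c$ structure gives a fundamental class in $K_n(M)$, and $g_*$ maps it to a generator of $\widetilde K_n(S^n)$. So Proposition~\ref{prop:detect} applies, and $\kappa(\beta)=\kappa(\beta')$.

By Theorem~\ref{thmC} there are $r$ classes $\beta$ on which $\kappa$ takes distinct values. The corresponding Lagrangians $L_M(\beta)$ are pairwise not Hamiltonian isotopic.
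\end{proof}

\begin{thebibliography}{AACK}

\bibitem[Ab]{Abouzaid} M.~Abouzaid, \emph{Nearby Lagrangians with vanishing Maslov class}, Invent. Math. 189 (2012).

\bibitem[AACK]{AACK} M.~Abouzaid, D.~Álvarez-Gavela, S.~Courte and T.~Kragh, \emph{Normal invariant of nearby Lagrangians via twisted derivative}, arXiv:2505.12515.

\bibitem[ACGK]{ACGK} M.~Abouzaid, S.~Courte, S.~Guillermou and T.~Kragh, \emph{Twisted generating functions and the nearby Lagrangian conjecture}, arXiv:2011.13178.

\bibitem[AK]{AK} M.~Abouzaid and T.~Kragh, \emph{Simple homotopy equivalence of nearby Lagrangians}, Acta Math. 220 (2018).

\bibitem[Ad]{Adams} J.~F.~Adams, \emph{On the groups $J(X)$. IV}, Topology 5 (1966).

\bibitem[AHS]{AHS} J.~F.~Adams, A.~S.~Harris and R.~M.~Switzer, \emph{Hopf algebras of cooperations for real and complex K-theory}, Proc. London Math. Soc. 23 (1971).

\bibitem[AIS]{AIS} D.~Álvarez-Gavela, K.~Igusa and M.~Sullivan, \emph{Legendrian and Lagrangian higher torsion}, arXiv:2603.28007.

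\bibitem[Bö]{Bokstedt} M.~Bökstedt, \emph{The rational homotopy type of $\Omega\mathrm{Wh}^{\mathrm{Diff}}(*)$}, Algebraic topology, Aarhus 1982, Lecture Notes in Math. 1051, Springer, 1984.

\bibitem[Bo1]{Bousfield1} A.~K.~Bousfield, \emph{The localization of spectra with respect to homology}, Topology 18 (1979).

\bibitem[Bo2]{Bousfield2} A.~K.~Bousfield, \emph{Uniqueness of infinite deloopings for K-theoretic spaces}, Pacific J. Math. 129 (1987).

\bibitem[Ch]{Chekanov} Yu.~Chekanov, \emph{Critical points of quasi-functions and generating families of Legendrian manifolds}, Funct. Anal. Appl. 30 (1996).

\bibitem[CSS]{CSS} D.~Crowley, T.~Schick and W.~Steimle, \emph{The Gromoll filtration, Toda brackets and positive scalar curvature}, J. Topol. 11 (2018).

\bibitem[DGI]{DGI} G.~Dimitroglou Rizell, E.~Goodman and A.~Ivrii, \emph{Lagrangian isotopy of tori in $S^2\times S^2$ and $\mathbf{C}P^2$}, Geom. Funct. Anal. 26 (2016).

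\bibitem[EG]{EG} Y.~Eliashberg and M.~Gromov, \emph{Lagrangian intersection theory: finite-dimensional approach}, Amer. Math. Soc. Transl. Ser. 2, 186 (1998).

\bibitem[GWY]{GWY} Y.~Gao, W.~Wu and T.~Yuan, \emph{Nearby Lagrangians in the cotangent bundle of the Klein bottle}, arXiv:2611.01506.

\bibitem[Gu]{Guillermou} S.~Guillermou, \emph{Quantization of conic Lagrangian submanifolds of cotangent bundles}, arXiv:1212.5818.

\bibitem[Hi]{Hind} R.~Hind, \emph{Lagrangian unknottedness in Stein surfaces}, Asian J. Math. 16 (2012).

\bibitem[Kr1]{Kragh1} T.~Kragh, \emph{Parametrized ring-spectra and the nearby Lagrangian conjecture}, Geom. Topol. 17 (2013).

\bibitem[Kr2]{Kragh2} T.~Kragh, \emph{Generating functions in $\mathbf{R}^{2n}$ and the Hatcher--Waldhausen map}, arXiv:1804.02557.

\bibitem[OAI]{OpenAI} OpenAI, \emph{A counterexample to the nearby Lagrangian conjecture}, preprint, September 2026, github.com/openai/math.

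\bibitem[PS]{PS} N.~Porcelli and I.~Smith, \emph{Bordism from quasi-isomorphism}, arXiv:2509.21587.

\bibitem[Ra1]{Ravenel1} D.~C.~Ravenel, \emph{Localization with respect to certain periodic homology theories}, Amer. J. Math. 106 (1984).

\bibitem[Ra2]{Ravenel2} D.~C.~Ravenel, \emph{Nilpotence and periodicity in stable homotopy theory}, Ann. of Math. Studies 128, Princeton Univ. Press, 1992.

\bibitem[Ro1]{Rognes1} J.~Rognes, \emph{The Hatcher--Waldhausen map is a spectrum map}, Math. Ann. 299 (1994).

\bibitem[Ro2]{Rognes2} J.~Rognes, \emph{Two-primary algebraic K-theory of pointed spaces}, Topology 41 (2002).

\bibitem[Wa]{Waldhausen} F.~Waldhausen, \emph{Algebraic K-theory of spaces, a manifold approach}, Current trends in algebraic topology, Part 1, CMS Conf. Proc. 2, Amer. Math. Soc., 1982.

\bibitem[WJR]{WJR} F.~Waldhausen, B.~Jahren and J.~Rognes, \emph{Spaces of PL manifolds and categories of simple maps}, Ann. of Math. Studies 186, Princeton Univ. Press, 2013.

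\end{thebibliography}

\end{document}
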